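\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{thm}{Theorem}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\Bm}{\mathbb B^m}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ca}{\mathrm{can}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The Milnor--Wood inequality on varieties of general type]{A short proof of the Milnor--Wood inequality\\ on varieties of general type}
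\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koziarz and Maubon bounded the Toledo invariant of representations of the fundamental group of a variety of general type into Hermitian Lie groups of rank at most two, and described the representations attaining the bound. We give a short proof of their theorem. The inequality comes from a filtration defined by linear algebra and preserved by the square of the Higgs field. The case of equality comes from the commutant of the Higgs field. The argument does not depend on the rank, and proves the theorem for all the groups $\SU(p,q)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold and $\rho$ a representation of $\pi_1(X)$ in a simple Lie group $G$ of Hermitian type. Pulling back the K\"ahler form of the symmetric space of $G$ by an equivariant map gives a class in $H^2(X,\R)$, whose degree is the Toledo invariant $\tau(\rho)$. When $X$ is a quotient of the ball $\Bm$, this number obeys an inequality of Milnor--Wood type, due in general to Burger and Iozzi~\cite{BI}. The representations for which it is an equality are called maximal. For $G$ of rank one they were determined by Toledo~\cite{To} and Corlette~\cite{C}. For $m\geq 2$, Koziarz and Maubon treated classical groups of rank two in~\cite{KM1}. They reached higher rank in~\cite{KM3}, using the dynamics of the foliation of $\mathbb PT_X$ by complex geodesics.

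In~\cite{KM2}, the same authors defined $\tau(\rho)$ on any variety of general type, where no such foliation is available. They proved the following result for $\rk G\leq 2$.

\begin{thm}
Let $X$ be a smooth variety of general type, of dimension $m\geq2$, with canonical model $X_\ca$. Let $G$ be one of the groups $\SU(p,q)$ with $p\geq q\geq 1$, $\Spin(p,2)$ with $p\geq3$, or $\Sp(n,\R)$. Every representation $\rho:\pi_1(X)\to G$ satisfies
$$
|\tau(\rho)|\leq \rk G\,\frac{K_{X_\ca}^m}{m+1}.
$$
The two sides are equal exactly when $G=\SU(p,q)$, $p\geq qm$, and the universal cover of $X_\ca$ has a $\rho$-equivariant, holomorphic or antiholomorphic, proper embedding in the symmetric space of $G$ whose image is a totally geodesic ball $\Bm$ of holomorphic sectional curvature $-1/q$. In that case $X_\ca$ is a smooth ball quotient and $\rho$ is faithful with discrete image.
\end{thm}

In rank two, the proof of the inequality in~\cite{KM2} relies on~\cite{KM1}. There the Higgs bundle of $\rho$ is deformed to a system of Hodge bundles by the $\C^\star$-action on Simpson's moduli space, and the possible limits are examined in turn. The equality case of~\cite{KM2} requires a second polarization and a curvature computation inspired by Eyssidieux and Mok. Costantini and Greb~\cite{CG} follow the same route in their extension to klt varieties. Both~\cite{KM2} and~\cite{CG} expect the restriction on the rank to be unnecessary, and we know of no earlier proof of this. For representations that can be deformed to ones with a holomorphic equivariant map, see Spinaci~\cite{Sp}.

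\medskip

Our starting point is the argument given in~\cite{KM2} for $\SU(p,1)$. The Higgs bundle of a reductive representation in $\SU(p,q)$ is a sum $W\oplus V$ with $\tau(\rho)=\deg W$, and its Higgs field $\theta$ has a component $\beta:W\otimes T_X\to V$. The degree of $W\oplus\operatorname{Im}\beta$ is nonpositive. If $W$ is a line bundle, the semistability of $T_X$ bounds $\deg\operatorname{Im}\beta$ from below, and the inequality follows. In higher rank $W$ may be unstable, and its Harder--Narasimhan filtration need not be preserved by $\theta^2$.

We filter $W$ instead according to the ratios $\rk\beta(S\otimes T_X)/\rk S$ of its subsheaves $S$. This filtration depends only on the linear map $\beta$ at the generic point. Since $\theta^2$ commutes with $\beta$, it preserves the filtration, and the rank one argument then applies to the graded pieces. No moduli space, deformation or list of Hodge types is involved.

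When $\rho$ is maximal, we observe that $\End W$ extends to a flat algebra of endomorphisms commuting with $\theta$. This exhibits the totally geodesic ball with no curvature estimate. The smoothness of $X_\ca$ then follows from Taylor's formula.

\medskip

Several of these ideas have ancestors. Our filtration is the Harder--Narasimhan filtration of a representation of the Kronecker quiver. Using a canonical flag of the generic fiber to estimate degrees goes back to Ramanan and Ramanathan~\cite{RR}. For variations of Hodge structure of weight one, where $\theta^2=0$, Viehweg and Zuo~\cite{VZ1,VZ2} obtained Arakelov inequalities from Harder--Narasimhan filtrations, and tensor decompositions in the case of equality; our use of $\End W$ is in their spirit. The holomorphicity of the harmonic map and its descent to the canonical model are obtained as in~\cite{KM2}. The use of Taylor's formula is borrowed from Zariski's lemma on derivations~\cite{Z}.

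Sections~\ref{bundle} and~\ref{degrees} recall the definition of $\tau(\rho)$ and the general facts we need. The inequality is proved in Subsection~\ref{inequality}, and maximal representations are described in Subsection~\ref{equality}.

\section{The bundles attached to a representation}\label{bundle}

Let $X$ be a projective manifold, $\wt X$ its universal cover and $\Gamma=\pi_1(X)$. Let $\Y$ be the symmetric space of $G$. The negative generator of the Picard group of the compact dual of $\Y$, pulled back by a smooth $\rho$-equivariant map $f:\wt X\to\Y$, descends to a complex line bundle $\cL_\rho$ on $X$. Its Chern class does not depend on $f$, and is unchanged when $\rho$ is deformed. Concretely:

\smallskip

-- For $G=\SU(p,q)$, let $\E=\C^{p+q}$ carry a Hermitian form $\langle\,,\rangle$ of signature $(p,q)$. Then $\Y$ is the set of negative definite $q$-planes in $\E$. The planes $f(x)$ form a subbundle $W$ of the flat bundle $(E,D)$ defined by $\rho$, and $\cL_\rho=\det W$. We use the same formula for representations in $\U(p,q)$. Writing the planes as graphs identifies $\Y$ with $\{Z\in M_{p,q}(\C):I_q-Z^\star Z>0\}$. The invariant K\"ahler form with minimal holomorphic sectional curvature $-1$ is
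\begin{equation}\label{kahler}
\omega_\Y=-2i\,\partial\bar\partial\log\det(I_q-Z^\star Z),\qquad\text{so that}\qquad c_1(\cL_\rho)=\tfrac1{4\pi}[f^\star\omega_\Y].
\end{equation}

-- For $G=\Sp(n,\R)\subset\SU(n,n)$, the space $\Y$ consists of the negative $n$-planes that are Lagrangian. The inclusion changes neither $\cL_\rho$ nor the rank of the group.

\smallskip

-- The group $\Spin(p,2)$ acts through $\SO_0(p,2)\subset\SU(p,2)$. Here $\Y$ is a component of the set of negative lines $\ell\subset\C^{p+2}$ that are isotropic for the invariant bilinear form, and $\cL_\rho$ has fibers $f(x)$. The map $\ell\mapsto\ell\oplus\bar\ell$ is a totally geodesic embedding in the symmetric space of $\SU(p,2)$.

\medskip

Suppose that $\rho$ has values in $\U(p,q)$ or $\SO_0(p,2)$ and is reductive, meaning that $\E$ is a semisimple $\Gamma$-module. By Corlette's theorem~\cite{C} we can take $f$ harmonic. Let $V=W^\perp$, and let $h$ be the metric on $E=W\oplus V$ obtained by changing the sign of $\langle\,,\rangle$ on $W$. Write
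$$
D=\nabla+\theta+\theta^\star,
$$
where the unitary connection $\nabla$ preserves $W$ and $V$, and the $(1,0)$-form $\theta$ exchanges them. Then $E$ is a \emph{harmonic bundle}~\cite[\S1]{S2}: the operator $\nabla^{0,1}$ is a holomorphic structure, $\theta$ is holomorphic, and
$$
\theta(\xi)\theta(\eta)=\theta(\eta)\theta(\xi)\qquad\text{for all }\xi,\eta\in T_X.
$$
We denote the two components of $\theta$ by $\beta:W\otimes T_X\to V$ and $\gamma:V\otimes T_X\to W$. A \emph{Higgs subsheaf} is a coherent subsheaf stable under all the $\theta(\xi)$.

\section{Degrees on a variety of general type}\label{degrees}

By~\cite{BCHM}, a smooth variety of general type has a canonical model $X_\ca$. This is a normal projective variety with canonical singularities and ample $\mathbb Q$-Cartier canonical divisor. The fundamental group is a birational invariant of smooth complete varieties, so we assume from now on that $X$ is projective and has a birational morphism $\varphi:X\to X_\ca$. For a coherent sheaf $F$ on $X$ we put
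$$
\deg F=c_1(F)\cdot(\varphi^\star K_{X_\ca})^{m-1},\qquad \mu(F)=\deg F/\rk F\quad(\text{if }\rk F>0).
$$

\begin{defi}[\cite{KM2}]
The Toledo invariant of $\rho$ is $\tau(\rho)=\deg\cL_\rho$.
\end{defi}

By the projection formula, it does not depend on the choice of the model $X$.

The map $\varphi$ is an isomorphism over the complement of a subvariety of codimension at least two in $X_\ca$. Let $X^0\subset X$ be the preimage of this complement. As $K_{X_\ca}$ is ample, an effective divisor on $X$ has nonnegative degree, and has degree zero if and only if it does not meet $X^0$. In particular, saturating a subsheaf cannot decrease its degree, and
$$
\mu(T_X)=-\nu,\qquad\text{where}\quad \nu:=K_{X_\ca}^m/m>0 .
$$
We use two theorems about $\varphi$. The second is already implicit in the statement of the main theorem, since it makes $\Gamma$ act on the universal cover $\wt X_\ca$ of $X_\ca$.

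\begin{thm}[Enoki~\cite{En}]
The bundle $T_X$ is semistable for the slope $\mu$.
\end{thm}

\begin{thm}[Takayama~\cite{Ta}]
The map $\varphi$ induces an isomorphism $\pi_1(X)\to\pi_1(X_\ca)$.
\end{thm}

Just as for an ample polarization, torsion free sheaves have Harder--Narasimhan filtrations, and tensor products of semistable sheaves are semistable modulo torsion~\cite[\S2 and Theorem~4.2]{GKP}. Hence, if $A$ is torsion free and semistable,
\begin{equation}\label{quot}
\deg B\geq(\mu(A)-\nu)\rk B\qquad\text{for every coherent quotient $B$ of $A\otimes T_X$.}
\end{equation}

Finally, Simpson's polystability of harmonic bundles persists for this polarization. This was noted in~\cite{KM2}; here is a proof.

\begin{lemma}\label{CW}
A Higgs subsheaf $F$ of a harmonic bundle on $X$ has $\deg F\leq0$. If $\deg F=0$, the saturation of $F$ is a subbundle stable under $\nabla$, $\theta$ and $\theta^\star$. In particular it is flat, and is itself a harmonic bundle.
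\end{lemma}

\begin{proof}
We may assume $F$ saturated. Let $\Pi$ be the orthogonal projection onto $F$, defined on the Zariski open set $U$ where $F$ is a subbundle. The Chern--Weil formula (\cite[Lemma~3.2]{S1}, see also~\cite[V.8]{K}) says that for every K\"ahler form $\omega'$,
$$
c_1(F)\cdot[\omega']^{m-1}=-\int_U\Theta\wedge\omega'^{\,m-1}.
$$
Here $\Theta$ is, up to a positive constant, the semipositive $(1,1)$-form associated with $\xi\mapsto|\nabla_{\bar\xi}\Pi|^2+|[\theta(\xi),\Pi]|^2$. Represent $\varphi^\star K_{X_\ca}$ by a multiple $\omega$ of the pull-back of a Fubini--Study form, so that $\omega\geq0$ on $X$ and $\omega>0$ on $X^0$. Taking $\omega'=\omega+\varepsilon\omega_0$ with $\omega_0$ K\"ahler and letting $\varepsilon\to0$, we get $\deg F\leq-\int_U\Theta\wedge\omega^{m-1}\leq0$.

If $\deg F=0$ then $\Theta=0$. Being self-adjoint, $\Pi$ then commutes with $\nabla$, $\theta$ and $\theta^\star$, hence with $D$. So it is a constant matrix on the preimage of $U$ in $\wt X$, which is connected and dense. It therefore extends to $X$ with the same properties.
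\end{proof}

\section{Proof of the theorem}

\subsection{The Milnor--Wood type inequality}\label{inequality}

We begin with a reductive representation $\rho:\Gamma\to\U(p,q)$, $p\geq q\geq1$, and its harmonic bundle $E=W\oplus V$. For a coherent subsheaf $S\subset W$ we set
$$
I(S)=\beta(S\otimes T_X)\subset V,\qquad r(S)=\rk I(S).
$$

\begin{lemma}\label{filtration}
There are saturated subsheaves $0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_k=W$ and numbers $0\leq\lambda_1<\dots<\lambda_k\leq m$ such that, for $1\leq i\leq k$:
\begin{enumerate}
\item[(i)] the function
$$
\psi_i(S)=r(S)-r(W_{i-1})-\lambda_i\,(\rk S-\rk W_{i-1})
$$
is nonnegative for $W_{i-1}\subset S\subset W$, and vanishes at $S=W_i$;
\item[(ii)] $W_i\oplus I(W_i)$ is a Higgs subsheaf of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the generic fibers, which are vector spaces over $\C(X)$ and whose subspaces correspond to saturated subsheaves. Given $W_{i-1}\neq W$, let
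$$
\lambda_i=\min_{S\supsetneq W_{i-1}}\frac{r(S)-r(W_{i-1})}{\rk S-\rk W_{i-1}}\in[0,m].
$$
Then $\psi_i\geq0$. Since $I(S+S')=I(S)+I(S')$ and $I(S\cap S')\subset I(S)\cap I(S')$, we have
$$
\psi_i(S+S')+\psi_i(S\cap S')\leq\psi_i(S)+\psi_i(S').
$$
So a sum of zeros of $\psi_i$ is a zero of $\psi_i$, and we let $W_i$ be the largest one. If $W_i\neq W$, then $0<\psi_i(W_{i+1})=(\lambda_{i+1}-\lambda_i)\rk(W_{i+1}/W_i)$, so the $\lambda_i$ increase. This gives~(i).

Let $\xi,\eta$ be rational vector fields, and choose $c\in\C$ such that $u=\theta(\xi)\theta(\eta)-c\,\mathrm{Id}$ is invertible on the generic fiber of $E$. The automorphism $u$ preserves $W$ and $V$ and commutes with $\theta$. Hence $I(uS)=uI(S)$, and $S\mapsto uS$ preserves both $\rk$ and $r$. The filtration was defined by these two functions alone, so $uW_i=W_i$. Thus $\gamma(\xi)\beta(\eta)W_i\subset W_i$ for all $\xi$ and $\eta$. As $W_i$ is saturated, this gives~(ii).
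\end{proof}

Put $q_i=\rk(W_i/W_{i-1})$ and $w_i=\deg(W_i/W_{i-1})$. The sheaf $W_i/W_{i-1}$ may be unstable, but its image under $\beta$ satisfies the estimate~\eqref{quot} all the same.

\begin{lemma}\label{estimate}
We have $\deg I(W_i)-\deg I(W_{i-1})\geq\lambda_i(w_i-\nu q_i)$.
\end{lemma}

\begin{proof}
Let $W_{i-1}=S_0\subset\dots\subset S_l=W_i$ lift the Harder--Narasimhan filtration of $W_i/W_{i-1}$, with slopes $\mu_1>\dots>\mu_l$. The numbers $e_j=\psi_i(S_j)$ are nonnegative, and $e_0=e_l=0$. The sheaf $I(S_j)/I(S_{j-1})$ is a quotient of $(S_j/S_{j-1})\otimes T_X$, of rank $\lambda_i\rk(S_j/S_{j-1})+e_j-e_{j-1}$. By~\eqref{quot} and summation by parts,
\begin{align*}
\deg I(W_i)-\deg I(W_{i-1})&\geq\sum_{j=1}^l(\mu_j-\nu)\bigl(\lambda_i\rk(S_j/S_{j-1})+e_j-e_{j-1}\bigr)\\
&=\lambda_i(w_i-\nu q_i)+\sum_{j=1}^{l-1}(\mu_j-\mu_{j+1})\,e_j ,
\end{align*}
and the last sum is nonnegative.
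\end{proof}

\begin{prop}\label{ineq}
If $\rho:\Gamma\to\U(p,q)$ is reductive, then
$$
\tau(\rho)=\deg W\leq q\,\frac{m\nu}{m+1}=q\,\frac{K_{X_\ca}^m}{m+1}.
$$
In case of equality, $\beta$ is generically injective, so that $p\geq qm$, and $\deg(W\oplus I(W))=0$.
\end{prop}

\begin{proof}
Let $d_i=\deg(W_i\oplus I(W_i))$. Then $d_0=0$, and $d_i\leq0$ by Lemmas~\ref{CW} and~\ref{filtration}. Lemma~\ref{estimate} reads $(1+\lambda_i)w_i\leq\lambda_i\nu q_i+d_i-d_{i-1}$. Multiply by $c_i=1/(1+\lambda_i)$ and sum over $i$. With $c_{k+1}=0$, we obtain
$$
\deg W\leq\nu\sum_{i=1}^k\frac{\lambda_i}{1+\lambda_i}\,q_i+\sum_{i=1}^k(c_i-c_{i+1})\,d_i\leq q\,\frac{m\nu}{m+1},
$$
because $\lambda_i\leq m$ and the $c_i$ decrease. Equality forces $\lambda_i=m$ and $d_i=0$ for all $i$. Then $k=1$, $r(W)=qm$ and $\deg(W\oplus I(W))=0$.
\end{proof}

We can now prove the inequality for all the representations in the theorem.

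\medskip

\noindent\emph{The groups $\SU(p,q)$ and $\Sp(n,\R)$.}
Let $\rho:\Gamma\to\SU(p,q)$ be arbitrary. Choose a maximal $\rho$-invariant totally isotropic subspace $N\subset\E$, of dimension $s\geq0$. The induced representation $\rho'$ on $N^\perp/N$ has values in $\U(p-s,q-s)$. It is reductive, since by maximality each invariant subspace $P\subset N^\perp/N$ satisfies $P\cap P^\perp=0$.

The positive definite space $f(x)^\perp$ meets $N$ trivially, so $f(x)$ maps onto $\E/N^\perp$. The kernel $f(x)\cap N^\perp$ embeds in $N^\perp/N$ as a negative $(q-s)$-plane. Thus $W$ is an extension of a flat bundle by the corresponding bundle for $\rho'$, and
\begin{equation}\label{nonred}
\tau(\rho)=\tau(\rho')\leq(q-s)\frac{K_{X_\ca}^m}{m+1}.
\end{equation}
(Both sides vanish if $s=q$.) Replacing $\rho$ and $f$ by their complex conjugates changes the sign of $\tau$, which gives the lower bound.

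By~\eqref{nonred} a maximal representation has $s=0$. It is therefore reductive, and $p\geq qm$ by Proposition~\ref{ineq}. Since $m\geq2$, the inequality is strict for $\SU(n,n)$, and hence for $\Sp(n,\R)$.

\medskip

\noindent\emph{The group $\Spin(p,2)$.}
We show that $|\tau(\rho)|\leq\nu$. As $\nu<2m\nu/(m+1)$, this gives the inequality and excludes equality. We project $\rho$ to $\SO_0(p,2)$. The closure of its conjugacy class contains a reductive representation, with the same invariant, so we may assume $\rho$ reductive. Then $W=\cL_\rho\oplus\overline{\cL}_\rho$. This splitting is holomorphic, because $\nabla$ preserves the bilinear form of $W$ and hence its two isotropic lines.

Let $L$ be either summand and $L'$ the other, so that $\deg L'=-\deg L$. Composing $\theta^2$ with the projection onto $L'$ gives a morphism of semistable bundles
$$
L\otimes T_X\longrightarrow L'\otimes\Omega^1_X .
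$$
If it is nonzero, then $\deg L-\nu\leq-\deg L+\nu$. If it is zero, then $L\oplus I(L)$ is a Higgs subsheaf, so $\deg L+r(L)(\deg L-\nu)\leq0$ by~\eqref{quot} and Lemma~\ref{CW}. In both cases $\deg L\leq\nu$, as required.

\subsection{Maximal representations}\label{equality}

It remains to study equality for $G=\SU(p,q)$. Complex conjugation is an antiholomorphic isometry of $\Y$, so we may assume that $\tau(\rho)=qK_{X_\ca}^m/(m+1)$. We have seen that $\rho$ is reductive, and we keep the harmonic map $f$ and the notation above.

\begin{prop}\label{ball}
The map $f$ is holomorphic, and is an immersion over $X^0$. It takes its values in a closed totally geodesic ball $\cZ\subset\Y$ of dimension $m$ and holomorphic sectional curvature $-1/q$.
\end{prop}

\begin{proof}
By Proposition~\ref{ineq}, $\beta$ is injective at a general point. At such a point let $v\in V$, and let $\xi,\eta$ be independent tangent vectors. Since $\theta(\xi)$ and $\theta(\eta)$ commute, $\beta$ kills $\gamma(\eta)v\otimes\xi-\gamma(\xi)v\otimes\eta$, whence $\gamma(\xi)v=0$. So $\gamma=0$, and $W$ is stable under $D^{0,1}$. This means that $f$ is holomorphic, with differential $\beta:T_X\to\Hom(W,V)$.

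By Lemma~\ref{CW}, the saturation $E'=W\oplus V'$ of $W\oplus I(W)$ is a flat harmonic subbundle of $E$. It corresponds to a subspace $\E'\subset\E$ of signature $(qm,q)$ containing all the planes $f(x)$. The bundles $V'$ and $W\otimes T_X\simeq I(W)$ have the same rank and the same degree $-\deg W$. So the divisor of $\det\beta$ has degree zero, and $\beta:W\otimes T_X\to V'$ is an isomorphism over $X^0$. In particular $f$ is an immersion there.

Now consider the commutant
$$
\cA=\{(a,b)\in\End W\oplus\End V'\ :\ b\circ\beta=\beta\circ(a\otimes1)\}.
$$
It is a saturated subsheaf of the harmonic bundle $\End E'$, killed by the Higgs field $[\theta,\cdot\,]$. The projection $\cA\to\End W$ is injective, and bijective over $X^0$, so $\deg\cA=\deg\End W=0$. Lemma~\ref{CW} has two consequences. First, $\cA$ is a flat subbundle. Its fibers over $\wt X$ are thus one and the same algebra $\mathbb A\subset\End\E'$, which preserves every plane $f(x)$. Second, $[\theta(\eta)^\star,u]\in\cA$ for all $u\in\cA$. This bracket exchanges $W$ and $V'$, whereas elements of $\cA$ preserve them. Hence it vanishes, and $\cA$ commutes with $\theta^\star$.

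Fix $x_0\in\wt X$ above $X^0$, with tangent space $T$, and let $\W=f(x_0)$. The map $\mathrm{Id}\oplus\beta$ at $x_0$ gives identifications
$$
\E'=\W\otimes(\C\oplus T),\qquad\mathbb A=\End(\W)\otimes1 .
$$
The $q$-planes of $\E'$ preserved by $\mathbb A$ are the $\W\otimes\ell$, with $\ell$ a line in $\C\oplus T$. So $f$ takes its values in the closed set $\cZ\subset\Y$ of negative planes of this form.

For $\xi,\eta\in T$, the endomorphism $\beta(\eta)^\star\beta(\xi)$ of $\W$ commutes with $\End\W$, so it is a scalar $\kappa(\xi,\eta)$. The Hermitian form $\kappa$ is positive definite, and
$$
\langle w\otimes(t,\xi),\,w'\otimes(t',\eta)\rangle=h(w,w')\,\bigl(\kappa(\xi,\eta)-t\,\overline{t'}\bigr).
$$
It follows that $\U(\W)\times\U(\E'^\perp)$ acts on $\E$ by isometries. Its fixed set in $\Y$ is $\cZ$, which is therefore totally geodesic. In orthonormal bases, $\cZ$ consists of the matrices $Z={}^t(z_1I_q,\dots,z_mI_q,0)$ with $z\in\Bm$. For these, $\det(I_q-Z^\star Z)=(1-|z|^2)^q$, so the induced curvature is $-1/q$ by~\eqref{kahler}.
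\end{proof}

To pass to the canonical model we use a form of the purity of the branch locus which requires no finiteness hypothesis.

\begin{lemma}\label{purity}
Let $M$ be a connected normal complex space of dimension $m$. Let $g:M\to\C^m$ be holomorphic, and locally biholomorphic outside an analytic subset of codimension at least two. Then $M$ is smooth and $g$ is locally biholomorphic everywhere.
\end{lemma}

\begin{proof}
Let $x\in M$; we may assume $g(x)=0$. The coordinate vector fields of $\C^m$ lift to $M$ outside the given subset. Holomorphic functions extend across that subset by normality, so the lifts define commuting derivations $\partial_1,\dots,\partial_m$ of $\cO_{M,x}$, with $\partial_ig_j=\delta_{ij}$. By the Leibniz rule, the Taylor expansion
$$
u\longmapsto\sum_{\alpha\in\mathbb N^m}(\partial^\alpha u)(x)\,\frac{t^\alpha}{\alpha!}
$$
is a local homomorphism $\cO_{M,x}\to\C[[t_1,\dots,t_m]]$. It sends $g_j$ to $t_j$, so its extension to the completion $\widehat\cO_{M,x}$ is surjective. The completion of a normal analytic local ring is a domain, here of dimension $m$, so this surjection is an isomorphism. Hence $\cO_{M,x}$ is regular and the $g_j$ are local coordinates.
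\end{proof}

\begin{proof}[End of the proof of the theorem]
By Takayama's theorem, $\varphi$ lifts to a proper modification $\wt\varphi:\wt X\to\wt X_\ca$. Since $\wt X_\ca$ is normal, holomorphic functions on $\wt X$ descend to it. So $f=g\circ\wt\varphi$ for a holomorphic $\rho$-equivariant map $g:\wt X_\ca\to\cZ\simeq\Bm$. By Proposition~\ref{ball} and Lemma~\ref{purity}, $X_\ca$ is smooth and $g$ is a local biholomorphism.

The metric $g^\star\omega_\Y$ descends to the compact manifold $X_\ca$, so it is complete. Therefore $g$ is a covering of $\cZ$, and hence a biholomorphism onto $\cZ$. This is the required proper embedding. The group $\Gamma$ acts through $\rho$ freely and properly discontinuously on $\cZ$, so $\rho$ is faithful with discrete image.

Conversely, suppose that an embedding $g$ as in the theorem exists. Then $X_\ca$ is smooth and $g^\star\omega_\Y=\pm q\,\omega_1$, where $\omega_1$ is a K\"ahler form on $X_\ca$ of constant holomorphic sectional curvature $-1$. For such a form, $c_1(K_{X_\ca})=\frac{m+1}{4\pi}[\omega_1]$. Applying~\eqref{kahler} to $g\circ\wt\varphi$ gives $c_1(\cL_\rho)=\pm\frac q{m+1}\,\varphi^\star c_1(K_{X_\ca})$, and so $|\tau(\rho)|=qK_{X_\ca}^m/(m+1)$.
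\end{proof}

\end{document}
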